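# A Tight Treewidth Bound for Embedding Minor-Free Metrics with Applications

Claude

*Autonomous unpublished manuscript*

**Abstract**

We consider stochastic embeddings of shortest path metrics into graphs of small treewidth. Given an edge-weighted graph on $n$ vertices, such an embedding is a random graph in which no distance shrinks and every distance grows by a factor of at most $1+\varepsilon$ in expectation. For planar graphs, the best known treewidth was $O(\varepsilon^{-1}\log^3 n)$, against a lower bound of $\Omega(\log n)$. We close this gap for every excluded minor, using a separator theorem that does not depend on the number of distance scales. We obtain the following results:

- Embeddings of $K_h$-minor-free metrics with treewidth $O(h^3\varepsilon^{-1}\log n)$, improving over the polylogarithmic bound of [Cohen-Addad, Le, Pilipczuk, Pilipczuk, FOCS'23] and the planar bound $O(\varepsilon^{-1}\log^3 n)$ of [Chang, Cohen-Addad, Conroy, Le, Pilipczuk, Pilipczuk, SODA'25]. Grids require treewidth $\Omega(\varepsilon^{-1}\log n)$ whenever $\varepsilon\ge n^{-1/4}$.
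- Deterministic polynomial-time approximation schemes for $k$-MST and $k$-stroll in minor-free graphs. For $k$-MST, the best previous scheme took quasi-polynomial time, even in planar graphs [Cohen-Addad, STOC'22].

## 1 Introduction

Metric embeddings are a basic tool of approximation algorithms. One replaces the input metric by a simpler one, solves the problem there, and maps the solution back. Random trees serve this purpose for every metric [4, 16], but they lose a logarithmic factor even on grids [1]. An approximation scheme can only afford a factor of $1+\varepsilon$. Graphs of small treewidth are then the natural target, since they still allow dynamic programming.

Let $G=(V,E,w)$ be a connected graph with $n$ vertices and positive edge lengths. A *host* for $G$ is an edge-weighted graph $H$ whose vertex set contains $V$, such that $\mathrm{dist}_H(u,v)\ge \mathrm{dist}_G(u,v)$ for all $u,v\in V$. A distribution over hosts has *expected distortion* $1+\varepsilon$ if

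$$\mathbb E[\mathrm{dist}_H(u,v)]\le(1+\varepsilon)\cdot \mathrm{dist}_G(u,v)\qquad\text{for all }u,v\in V.$$

For planar graphs, the hosts need treewidth $\Omega(\log n)$ [6]; see also [7]. Cohen-Addad, Le, Pilipczuk and Pilipczuk [14] proved that for minor-free graphs, it suffices to have treewidth polynomial in $\varepsilon^{-1}$, $\log n$ and the logarithm of the aspect ratio. Chang et al. [9] reduced the bound to $O(\varepsilon^{-1}\log^3 n)$ for planar graphs of polynomial aspect ratio. The optimal treewidth remained open.

The power of the logarithm matters for algorithms. Many connectivity problems can be solved in time $2^{O(t)}\mathrm{poly}(n)$ on graphs of treewidth $t$. This is polynomial for $t=O(\log n)$, but only quasi-polynomial for any larger power of $\log n$.

### 1.1 Our Results

We determine the optimal treewidth for every fixed excluded minor. Throughout, $h\ge4$ and $\varepsilon\in(0,1]$.

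**Theorem 1.1.** *Every connected edge-weighted $K_h$-minor-free graph on $n\ge 2$ vertices embeds with expected distortion $1+\varepsilon$ into hosts of treewidth*

$$O\left(h^3\cdot\varepsilon^{-1}\cdot\log n\right).$$

*The distribution is uniform over a list of hosts with vertex set $V$. The list and the tree decompositions can be computed deterministically, in time polynomial in the input size and $\varepsilon^{-1}$.*

The bound does not depend on the aspect ratio. Its proof is self-contained and does not use the graph minor structure theorem. The dependence on both $n$ and $\varepsilon$ is tight, already for unweighted planar graphs. We make no such claim for $h$.

**Theorem 1.2.** *Let $\varepsilon\ge n^{-1/4}$. Every embedding of the $\sqrt n\times\sqrt n$ grid with expected distortion $1+\varepsilon$ uses a host of treewidth*

$$\Omega\left(\varepsilon^{-1}\cdot\log n\right).$$

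Theorem 1.1 yields a $(1+\varepsilon)$-approximation in time $n^{O(h^3/\varepsilon)}$ for $k$-MST, which asks for a shortest tree spanning $k$ vertices. To our knowledge, no polynomial-time approximation scheme was known even in planar graphs. The applications are given in Section 5.

### 1.2 Our Techniques and Related Work

**Embeddings via Hierarchical Partitions.** Table 1 lists the known bounds.

| Reference | Graphs | Treewidth |
|---:|:---:|:---:|
| Carroll, Goel (ESA'04) [6] | planar | $\Omega(\log n)$ |
| Cohen-Addad, Le, Pilipczuk, Pilipczuk (FOCS'23) [14] | minor-free | $\mathrm{poly}(\varepsilon^{-1},\log n)$ |
| Chang et al. (SODA'25) [9] | planar | $O(\varepsilon^{-1}\log^3 n)$ |
| **This paper** | $K_h$-minor-free | $O(h^3\varepsilon^{-1}\log n)$ |
| **This paper** | grids | $\Omega(\varepsilon^{-1}\log n)$ |

Table 1: Treewidth for expected distortion $1+\varepsilon$. The bounds of [9, 14] are stated for polynomial aspect ratio.

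The general plan goes back to Arora [3]: cut the graph recursively, and reroute the cut edges through a few *portals*. In [9, 14], the cuts are assembled from the clusters of a random hierarchical partition, which has one level per distance scale. Each edge thus pays for the number of scales as well as for the depth of the recursion. To reach treewidth $O(\log n)$, it may only pay for the depth.

**Paying Once for All Scales.** Cohen-Addad, Draganov, Russo, Saulpic and Schwiegelshohn [12] met a similar obstacle for clustering coresets. The range space of metric balls controls each scale well, but treating the scales separately multiplies the coreset size by their number. Their layering argument processes the scales in increasing order. A center that matters at a small scale is snapped to one representative, which stands in for it at all larger scales. The scales then share a single budget of centers.

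Our accounting for portals resembles this one for centers. We use no theorem of [12], and we do not need its gaps between scales. We give each vertex a *mass*, its share of the objective, and we measure balls by mass rather than by radius. Call a ball *heavy* if its mass is at least a threshold $\theta$, and *light* otherwise. We use two properties.

**Property 1.** A portal chosen for a heavy ball also serves every larger ball that meets it. Scanning balls by increasing radius therefore spends only one portal per $\theta$ units of mass, over all scales together.

**Property 2.** A radius of a light ball can be enclosed in a cheap cut with a single portal. This portal serves all distance scales around it.

The scan in Property 1 is the greedy rule of Mettu and Plaxton [21], also used for density nets [8]. It takes the place of a net for metric balls, which sampling with the VC dimension would provide only with an extra logarithmic factor. The sets in Property 2 are a multiplicative variant of the cones of Elkin et al. [15].

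**Linking or Cutting.** The two properties give a dichotomy, valid in every graph. Two vertex sets can either be linked by a connected set with a cheap boundary, or separated by a cheap cut. We insert this dichotomy into the argument of Alon, Seymour and Thomas [2], which tries to grow a clique minor. For fixed $h$, the result is a balanced cut with $O(K)$ portals and relative error $O(1/K)$.

**Keeping the Pieces Minor-Free.** Keeping every portal in all later bags would cost another factor of $\log n$. Instead, we route the cut edges along a shortest path forest and contract this forest, separately for each side. Both pieces are then minors of the current graph. Old portals are ordinary vertices in them, and later cuts can distribute these evenly.

### 1.3 Further Related Work

Talwar [23] embedded doubling metrics into polylogarithmic treewidth. For planar and minor-free graphs, embeddings whose error is additive in the diameter are studied in [13, 17, 18]. The reduction from expected distortion to a weighted average over edges is due to [1, 10]. Rerouting demands through portals also appears in Mądry's decompositions for cut problems [20].

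## 2 Framework

We first construct a single host that is good on average for given edge weights. A standard reweighting argument then produces the distribution.

### 2.1 Preliminaries

An *instance* $(G,\mu)$ is a connected graph $G=(V,E,w)$ with positive lengths, together with *demands* $\mu:E\to\mathbb R_{\ge0}$. For running times, all inputs are rational. The *load* of the instance is

$$M=\sum_{e\in E}\mu(e)w(e).$$

For an edge $e=uv$, we write $\mathrm{dist}_H(e)=\mathrm{dist}_H(u,v)$ and $\mathrm{dist}(e,Y)=\min\{\mathrm{dist}(u,Y),\mathrm{dist}(v,Y)\}$. We denote by $\partial S$ the set of edges with exactly one endpoint in $S$, adding a subscript if the graph is not clear. A vertex set is *connected* if it induces a connected subgraph. Two disjoint sets are *adjacent* if an edge joins them.

**Fact 2.1.** *If a set $X$ is divided into parts of size at most $|X|/2$, then the parts can be grouped into two classes, each of total size between $|X|/3$ and $2|X|/3$.*

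Indeed, if some part has size at least $|X|/3$, it forms one class. Otherwise, we collect parts until their total size first reaches $|X|/3$.

### 2.2 Splitting an Instance at Portals: Definitions

**Portal Cuts.** For $F\subseteq E$ and a nonempty set $Y\subseteq V$, let

$$\mathrm{cost}(F,Y)=\sum_{e\in F}\mu(e)\cdot \mathrm{dist}(e,Y).$$

The cost does not increase if $F$ shrinks or $Y$ grows. Moreover,

$$\mathrm{cost}(F\cup F',Y\cup Y')\le \mathrm{cost}(F,Y)+\mathrm{cost}(F',Y').\tag{1}$$

A *portal cut* consists of a partition $V=S_1\cup S_2$ and a nonempty set $Y\subseteq V$ of portals.

**Definition 2.2** (Good Cut)**.** *A portal cut is $K$-good for a set $X\subseteq V$ if*

$$|X\cap S_1|,\,|X\cap S_2|\le\tfrac23|X|,\qquad |Y|\le10h^2K,\qquad \mathrm{cost}(\partial S_1,Y)\le\frac{20h}{K}\cdot M.$$

**Pieces.** Given a portal cut, fix a shortest path forest rooted at $Y$. The *root path* of a vertex $v$ is its path to $Y$ in this forest, and has length $\mathrm{dist}(v,Y)$. For $i\in\{1,2\}$, let $V_i=S_i\cup Y$. Let $a_i(v)$ be the first vertex of $V_i$ on the root path of $v$. In particular, $a_i(v)=v$ for $v\in V_i$.

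The *piece* $G_i$ has vertex set $V_i$. It contains the edge $a_i(u)a_i(v)$ whenever $uv\in E$ and $a_i(u)\ne a_i(v)$. The length of an edge of $G_i$ is the distance between its endpoints in $G$. After deleting consecutive repetitions, $a_i$ maps walks in $G$ to walks in $G_i$.

**Routes.** Each edge $e=xy$ of $G$ receives a *route* from $x$ to $y$ through the pieces.

- If $x,y\in S_i$, the route is the edge $xy$ of $G_i$.
- Otherwise, name the endpoints so that $\mathrm{dist}(x,Y)\le\mathrm{dist}(y,Y)$, and let $x\in S_i$ and $y\in S_j$. Let $\pi$ be the root path of $x$, ending at $p\in Y$. Let $y\pi$ be the walk that starts with the edge $yx$ and continues along $\pi$. The route follows $a_i(\pi)$ from $x$ to $p$ in $G_i$, and then the reverse of $a_j(y\pi)$ from $p$ to $y$ in $G_j$.

Every traversal of an edge $f$ of $G_i$ by the route of $e$ contributes $\mu(e)$ to a new demand $\mu_i(f)$. We write $M_i$ for the load of $(G_i,\mu_i)$.

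### 2.3 The Recursive Splitting Algorithm

Fix $\delta\in(0,1]$. With $n$ the number of vertices of the original graph, set

$$D=2\lceil\log_{4/3}n\rceil,\qquad K=\lceil 80hD/\delta\rceil,\qquad s=10h^2K.$$

Each call receives a set $B$ of boundary vertices, which must appear in its root bag. The first call has depth $0$ and $B=\emptyset$.

**Algorithm 1** $\mathrm{Embed}(G,\mu,B)$

1. If $|V|\le12s$, return $G$ with the single bag $V$.
2. At even depth, let $X=V$. At odd depth, let $X\subseteq V$ be any superset of $B$ of size $6s$.
3. Compute a portal cut $(S_1,S_2,Y)$ that is $K$-good for $X$.
4. For $i=1,2$, let $B_i=(B\cap S_i)\cup Y$ and $H_i=\mathrm{Embed}(G_i,\mu_i,B_i)$.
5. Return $H=H_1\cup H_2$, keeping the shorter of any two parallel edges. Its decomposition has the root bag $B\cup Y$, whose children are the root bags of $H_1$ and $H_2$.

### 2.4 Outline of the Analysis

The main step is the following separator theorem, which we prove in Section 3.

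**Lemma 2.3.** *Let $(G,\mu)$ be a $K_h$-minor-free instance, let $K\ge5$ be an integer, and let $X\subseteq V$ satisfy $|X|\ge20K$. A portal cut that is $K$-good for $X$ exists and can be computed in polynomial time.*

The next three lemmas are proved in Section 4.

**Lemma 2.4.** *The pieces of a portal cut are connected minors of $G$. Distances in the pieces are at least those in $G$, and*

$$M_1+M_2\le M+2\,\mathrm{cost}(\partial S_1,Y).$$

**Lemma 2.5.** *On a $K_h$-minor-free instance, Algorithm 1 runs in polynomial time. It returns a host $H$ on $V$ and a tree decomposition with bags of size at most $12s$, such that*

$$\sum_{e\in E}\mu(e)\,\mathrm{dist}_H(e)\le(1+\delta)M.\tag{2}$$

**Lemma 2.6.** *Suppose that a procedure returns a host satisfying (2) for any given demands on $G$. With $\mathrm{poly}(|E|,\delta^{-1})$ calls to it, we can compute a list of its outputs over which the average of $\mathrm{dist}_H(e)$ is at most $(1+\delta)^4w(e)$, for every $e\in E$.*

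These lemmas imply the main theorem.

*Proof of Theorem 1.1.* Set $\delta=\varepsilon/8$, so that $(1+\delta)^4\le \exp(\varepsilon/2)\le1+\varepsilon$. Apply Lemma 2.6 to Algorithm 1 and draw $H$ uniformly from the list. By Lemma 2.5, its treewidth is less than $12s=O(h^3\varepsilon^{-1}\log n)$. For a shortest path $\pi$ between $u$ and $v$ in $G$,

$$\mathbb E[\mathrm{dist}_H(u,v)]\le\sum_{e\in\pi}\mathbb E[\mathrm{dist}_H(e)]\le(1+\varepsilon)\,\mathrm{dist}_G(u,v).\qquad\square$$

## 3 Portal Cuts

Sections 3.1 and 3.2 concern an arbitrary instance $(J,\mu)$, which need not exclude a minor. Distances, boundaries and costs are taken in $J$. We are given a threshold $\theta>0$ and vertex masses that satisfy

$$m(v)\ge\sum_{e\ni v}\mu(e)w(e).\tag{3}$$

Let $r(x)$ be the smallest radius at which the closed ball around $x$ has mass at least $\theta$, and denote this ball by $\mathrm{Ball}(x)$. If the total mass is less than $\theta$, set $r(x)=\infty$. In both cases,

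$$m(\{u:\mathrm{dist}(x,u)<r(x)\})<\theta.\tag{4}$$

### 3.1 A Single Light Ball

We begin with Property 2. An edge at distance $\rho$ from the portal pays $\rho$ when it is cut, so we cut it with probability proportional to $1/\rho$.

**Claim 3.1.** *Suppose that $\mathrm{dist}(x,y)\le r(x)$. In polynomial time, we can find a connected set $U$ containing $x$ and $y$ such that*

$$m(U\setminus\{y\})\le\theta\qquad\text{and}\qquad\mathrm{cost}(\partial U,\{y\})\le2\theta.$$

*Proof.* For $\alpha\in(0,1)$, define

$$f_\alpha(u)=\mathrm{dist}(x,u)+\alpha\cdot\mathrm{dist}(u,y),\qquad U_\alpha=\{u:f_\alpha(u)\le\mathrm{dist}(x,y)\}.$$

The set $U_\alpha$ contains $x$ and $y$. Moving a distance $\ell$ along a shortest path towards $x$ decreases the first term of $f_\alpha$ by $\ell$ and increases the second by at most $\alpha\ell$. Hence $U_\alpha$ is connected. Every $u\in U_\alpha\setminus\{y\}$ satisfies $\mathrm{dist}(x,u)<\mathrm{dist}(x,y)\le r(x)$, so (4) gives the bound on the mass.

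Now draw $\alpha$ uniformly. Edges incident to $y$ cost nothing. Consider an edge $e=uv$ with $u\ne y$. The function $f_\alpha$ is $2$-Lipschitz, so if $u\in U_\alpha$ and $v\notin U_\alpha$, then

$$\mathrm{dist}(x,y)-2w(e)<f_\alpha(u)\le\mathrm{dist}(x,y).$$

This has probability at most $2w(e)/\mathrm{dist}(u,y)$, and the edge then costs at most $\mu(e)\,\mathrm{dist}(u,y)$. By (3) and (4),

$$\mathbb E[\mathrm{cost}(\partial U_\alpha,\{y\})]\le\sum_{u:\ \mathrm{dist}(x,u)<r(x)}\ \sum_{e\ni u}2\mu(e)w(e)\le2\theta.$$

The sets $U_\alpha$ are nested, so we can list them and return the cheapest. $\square$

### 3.2 Combining Balls of Different Scales

**Lemma 3.2** (Link or Cut)**.** *Let $A,A'$ be nonempty vertex sets of $J$, let $K\ge1$ be an integer, and let $\bar m$ be an upper bound on the total mass. In polynomial time, we can find a nonempty set $Y$ and one of the following.*

- *A **link**: a connected set $U$ that meets both $A$ and $A'$, with*
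$$|Y|\le5K,\qquad m(U\setminus Y)\le5K\theta,\qquad\mathrm{cost}(\partial U,Y)\le10K\theta.$$
- *A **cut**: a set $S$ that contains $A$ and is disjoint from $A'$, with*
$$|Y|\le\frac{\bar m}{K\theta},\qquad\mathrm{cost}(\partial S,Y)\le\frac{2\bar m}{K}.$$

*Proof.* Form an unweighted graph $J^*$ on the vertices of $J$. Join $x$ and $y$ if they are adjacent in $J$, or if $\mathrm{dist}(x,y)\le\max\{r(x),r(y)\}$. Let the *layer* $L_i$ consist of the vertices at distance $i$ from $A$ in $J^*$.

**Case 1: $A'$ meets one of $L_0,\dots,L_{5K-1}$.** Let $Y$ be the vertex set of a shortest path from $A$ to $A'$ in $J^*$, so that $|Y|\le5K$. Each step of this path is an edge of $J$, or its endpoints satisfy the hypothesis of Claim 3.1 in some order. Let $U$ be the union of $Y$ and the sets that the claim provides for steps of the second kind.

Then $U$ is connected in $J$, and $m(U\setminus Y)\le5K\theta$. An edge leaving $U$ either has an endpoint in $Y$ and costs nothing, or it leaves one of the sets from the claim. By (1), the cost is at most $10K\theta$. Thus $U$ is a link.

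**Case 2: $A'$ avoids these layers.** Since $J^*$ is connected, the layers $L_0,\dots,L_{5K}$ are nonempty. All radii are finite, as otherwise $J^*$ would be complete. Divide the first $5K$ layers into $K$ groups of five consecutive layers. Some group

$$W=L_i\cup\dots\cup L_{i+4}$$

has mass at most $\bar m/K$. Let $W'=L_{i+1}\cup L_{i+2}\cup L_{i+3}$. Every vertex of $\mathrm{Ball}(u)$ is equal or adjacent to $u$ in $J^*$. In particular, $\mathrm{Ball}(u)\subseteq W$ for all $u\in W'$.

We first choose the portals. Scan the vertices $u\in W'$ by nondecreasing $r(u)$, and add $u$ to $Y$ if its ball is disjoint from the balls of all earlier portals. The chosen balls are disjoint subsets of $W$, each of mass at least $\theta$. Hence $|Y|\le\bar m/(K\theta)$. The ball of a rejected vertex meets a chosen ball of no larger radius, so

$$\mathrm{dist}(u,Y)\le2r(u)\qquad\text{for all }u\in W'.\tag{5}$$

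We next choose the cut. Let $P=\bigcup_{j\le i+1}L_j$ and $Q=\bigcup_{j\ge i+4}L_j$. Each $\mathrm{Ball}(u)$ lies within three consecutive layers, so it misses $P$ or $Q$. Therefore

$$\sigma(u):=\mathrm{dist}(u,P)+\mathrm{dist}(u,Q)>r(u).\tag{6}$$

For $\alpha\in(0,1)$, define

$$g_\alpha(u)=(1-\alpha)\,\mathrm{dist}(u,P)-\alpha\,\mathrm{dist}(u,Q),\qquad S_\alpha=\{u:g_\alpha(u)\le0\}.$$

The set $S_\alpha$ contains $P\supseteq A$ and avoids $Q\supseteq A'$.

Suppose that an edge $e=uv$ has $u\in S_\alpha$ and $v\notin S_\alpha$. Then $u\notin Q$ and $v\notin P$. As $u$ and $v$ lie in equal or consecutive layers, we get $u\in W'$. Since $g_\alpha$ is $1$-Lipschitz, we also get

$$-w(e)<g_\alpha(u)=\mathrm{dist}(u,P)-\alpha\sigma(u)\le0.$$

For uniform $\alpha$, this has probability at most $w(e)/\sigma(u)$. By (5) and (6), the edge then costs at most $2\mu(e)\sigma(u)$. Thus

$$\mathbb E[\mathrm{cost}(\partial S_\alpha,Y)]\le\sum_{u\in W'}\sum_{e\ni u}2\mu(e)w(e)\le2m(W)\le\frac{2\bar m}K.$$

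The sets $S_\alpha$ are nested, and we return the cheapest. $\square$

### 3.3 Balanced Cuts in Minor-Free Graphs

We now follow the strategy of [2], with links in place of small trees and cuts in place of small vertex separators.

*Proof of Lemma 2.3.* We assume $M>0$. If $M=0$, all costs vanish and the same proof applies with $M$ replaced by $1$. Set

$$m(v)=\sum_{e\ni v}\mu(e)w(e)+\frac{M}{|X|}\cdot\mathbb 1_{v\in X},\qquad\bar m=3M,\qquad\theta=\frac{M}{hK^2}.$$

These masses satisfy (3) in every connected induced subgraph $J$ of $G$. Distances in $J$ are at least those in $G$, so cost bounds obtained in $J$ remain valid in $G$. The two outcomes of Lemma 3.2 then have the following guarantees.

| Outcome | Portals | Cost |
|:---:|:---:|:---:|
| link | at most $5K$ | at most $10M/(hK)$ |
| cut | at most $3hK$ | at most $6M/K$ |

Call a vertex set *large* if it contains more than $|X|/2$ vertices of $X$, and *small* otherwise. Every link $U$ is small, because $hK\ge20$ and $|X|\ge20K$ give

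$$|U\cap X|\le5K+\frac{|X|}{M}\cdot5K\theta=5K+\frac{5|X|}{hK}\le\frac{|X|}2.$$

**The process.** We maintain a large connected set $R$ and a list of *branch sets*. The branch sets are connected, pairwise disjoint and disjoint from $R$. Every edge leaving $R$ ends in one of them. Each branch set $C$ has a portal set $Y_C$. Initially, $R=V$ and the list is empty.

A round starts by permanently discarding all branch sets that are not adjacent to $R$. It then selects a small nonempty set $U\subseteq R$ and a portal set $Y'$, as follows.

- *Opening.* If the branch sets are pairwise adjacent, pick any $v\in R$ and let $U=Y'=\{v\}$. Append $U$ to the list as a new branch set, with portal set $Y'$.

Otherwise, take two nonadjacent branch sets $C$ and $C'$, where $C'$ was opened later. Apply Lemma 3.2 to $J=G[R]$, with $A$ and $A'$ the sets of neighbors of $C$ and $C'$ in $R$. Let $Y'$ be the portal set it returns.

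- *Linking.* If the result is a link $U$, add $U$ to $C'$ and add $Y'$ to its portal set. The enlarged set is connected and adjacent to $C$.
- *Cutting.* If the result is a cut $S$, then $S$ or $R\setminus S$ is small. Suppose that $S$ is small. The other case is the same, with $C',A',R\setminus S$ in place of $C,A,S$. Let $U$ be the union of the components of $G[S]$ that meet $A$. Add $U$ to $C$, which stays connected, and *replace* its portal set by $Y'$. Note that $A\subseteq U$ and $\partial_JU\subseteq\partial_JS$.

If $G[R\setminus U]$ has a large component, this component becomes the new $R$ and the next round begins. Otherwise, we stop. Since $U$ has joined a branch set, the invariants are preserved. Since $R$ shrinks, there are at most $|V|$ rounds.

**Bounding one branch set.** Before an opening, the branch sets form a clique minor, so there are at most $h-1$ of them. The list therefore never has more than $h$ members.

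Each link added to a branch set makes it adjacent to an older one. At most $h-1$ older sets were present when it was opened, and adjacent sets stay adjacent because they only grow. Thus each branch set receives at most $h-1$ links.

Let $E(C,R)$ be the set of edges between $C$ and $R$. We track $|Y_C|$ and $\mathrm{cost}(E(C,R),Y_C)$.

- After $C$ is opened, they are $1$ and $0$.
- After a cutting step enlarges $C$, all its former neighbors in $R$ have been absorbed. Every edge from $C$ to the new $R$ thus lies in $\partial_JS$. The two quantities are then at most $3hK$ and $6M/K$, whatever their earlier values were.
- By (1), a link added to $C$ increases them by at most $5K$ and $10M/(hK)$.
- In all other rounds, $Y_C$ is unchanged and $E(C,R)$ can only shrink.

At the start of every round, we therefore have

$$|Y_C|\le8hK,\qquad\mathrm{cost}(E(C,R),Y_C)\le16M/K.\tag{7}$$

**The final cut.** Consider the last round, with $R$ and the portal sets $Y_C$ as they were at its start. Let

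$$F=\partial_GR\ \cup\ \partial_{G[R]}U,\qquad Y=Y'\cup\bigcup_CY_C.$$

The set $Y'$ and the edges $\partial_{G[R]}U$ also obey the bounds in (7). Using (1) and $h\ge4$, we obtain

$$|Y|\le8h(h+1)K\le10h^2K,\qquad\mathrm{cost}(F,Y)\le\frac{16(h+1)M}K\le\frac{20hM}K.$$

Every component of $G-F$ lies in $V\setminus R$, in $U$, or in a component of $G[R\setminus U]$. All of these sets are small. Fact 2.1 groups the components into sets $S_1$ and $S_2$, each with at most $2|X|/3$ vertices of $X$. As $\partial S_1\subseteq F$, this portal cut is $K$-good. $\square$

## 4 Distortion Bounds

This section proves the remaining lemmas of Section 2.4 and the lower bound.

### 4.1 Proof of Lemma 2.4

If $a_i(v)=x$, then $a_i$ maps the entire forest path from $v$ to $x$ onto $x$. The sets $a_i^{-1}(x)$ are therefore connected, and $G_i$ arises from $G$ by contracting them. Hence $G_i$ is a connected minor of $G$. Its edge lengths are distances in $G$, so no distance shrinks.

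The sum $M_1+M_2$ equals the sum over $e\in E$ of $\mu(e)$ times the length of the route of $e$. If $e\notin\partial S_1$, this route has length at most $w(e)$.

Let $e=xy\in\partial S_1$, with $\pi$, $i$ and $j$ as in Section 2.2. The walk $a_i(\pi)$ lists the vertices of $\pi$ that lie in $V_i$, in order. Likewise, $a_j(y\pi)$ is a subsequence of $y\pi$. By the triangle inequality, these two walks have lengths at most $\mathrm{dist}(x,Y)$ and $w(e)+\mathrm{dist}(x,Y)$. The route thus has length at most $w(e)+2\,\mathrm{dist}(e,Y)$. Summing over all edges proves the lemma. $\square$

### 4.2 Proof of Lemma 2.5

**Recursion.** By Lemma 2.4, every call receives a connected $K_h$-minor-free graph.

We claim that $|B|\le5s$ at even depth and $|B|\le6s$ at odd depth. A call at even depth passes on at most $5s+s$ boundary vertices to each child. A call at odd depth has $B\subseteq X$, and passes on at most $\frac23\cdot6s+s=5s$. Step 2 is therefore well defined. Since $|X|\ge6s\ge20K$ and $K\ge 5$, Lemma 2.3 implements Step 3.

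At even depth, a call with $|V|>12s$ creates pieces with at most $\frac23|V|+s\le\frac34|V|$ vertices. At odd depth, the number of vertices does not increase. The depth is thus at most $D$, and there are at most $2^{D+1}=n^{O(1)}$ calls. Each length or demand is a sum of polynomially many numbers from the previous depth, so all bit lengths stay polynomial.

**Treewidth.** By induction, $H_i$ has vertex set $V_i$ and a tree decomposition whose root bag contains $B_i=(B\cup Y)\cap V_i$. We have $V_1\cap V_2=Y$, and every edge of $H$ lies in $H_1$ or $H_2$. Hence Step 5 produces a tree decomposition of $H$ whose root bag contains $B$. Inner bags have size at most $7s$, and leaf bags have size at most $12s$.

**Distortion.** By induction and Lemma 2.4, every edge $uv$ of $H_i$ has length at least $\mathrm{dist}_{G_i}(u,v)\ge\mathrm{dist}_G(u,v)$. So $H$ is a host.

Let $\lambda=1+40h/K$. Lemma 2.4 and Definition 2.2 give $M_1+M_2\le\lambda M$. We show that a call whose recursion tree has height $j$ satisfies $\sum_e\mu(e)\,\mathrm{dist}_H(e)\le\lambda^jM$. This is clear for $j=0$. For $j>0$, we apply the triangle inequality along each route and then use induction:

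$$\sum_{e\in E}\mu(e)\,\mathrm{dist}_H(e)\le\sum_{i=1}^2\sum_{f\in E(G_i)}\mu_i(f)\,\mathrm{dist}_{H_i}(f)\le\lambda^{j-1}(M_1+M_2)\le\lambda^jM.$$

Finally, $\lambda^D\le\exp(40hD/K)\le\exp(\delta/2)\le1+\delta$. $\square$

### 4.3 Proof of Lemma 2.6

This is the multiplicative weights argument, as used for tree embeddings in [10]. Let $\Lambda=4|E|/\delta$ and $T=\lceil\Lambda\delta^{-2}\ln(2|E|)\rceil$. Start with $q_1(e)=1$ for every edge. In round $j\le T$, let $p_j(e)=q_j(e)/\sum_fq_j(f)$, and call the procedure with the demands

$$\mu(e)=\frac{p_j(e)+\delta/|E|}{w(e)}.$$

Their load is $1+\delta$. Let $H_j$ be the returned host, and let $\tau_j(e)=\mathrm{dist}_{H_j}(e)/w(e)$. By (2),

$$\sum_ep_j(e)\tau_j(e)\le(1+\delta)^2\qquad\text{and}\qquad\tau_j(e)\le\Lambda\ \text{ for all }e.$$

Update $q_{j+1}(e)=q_j(e)\,(1+\delta\tau_j(e)/\Lambda)$. The total weight grows by a factor of at most $\exp(\delta(1+\delta)^2/\Lambda)$ per round. Since $1+\delta x\ge(1+\delta)^x$ for $x\in[0,1]$, every edge satisfies

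$$\frac{\ln(1+\delta)}{\Lambda}\sum_{j=1}^T\tau_j(e)\le\ln q_{T+1}(e)\le\ln|E|+\frac{T\delta(1+\delta)^2}{\Lambda}.$$

Using $\ln(1+\delta)\ge\delta/(1+\delta)$ and the choice of $T$, we conclude that

$$\frac1T\sum_{j=1}^T\tau_j(e)\le(1+\delta)\left(\delta+(1+\delta)^2\right)\le(1+\delta)^4.\qquad\square$$

### 4.4 Proof of Theorem 1.2

As in the lower bounds of [1, 6], we show that every scale contributes to the distortion. Let $N=\sqrt n$. Some host $H$ in the distribution has average $\mathrm{dist}_H(e)$ at most $1+\varepsilon$ over the grid edges. Suppose that $H$ has a tree decomposition with bags of size at most $t$. The host may have additional vertices.

Fix an integer $j\ge2$ with $L=12jt\le N$, and consider an $L\times L$ block of the grid. By the separator property of tree decompositions, there is a bag $Z$ such that each component of $H-Z$ contains at most half of the block. Treat each vertex of $Z$ as a further part. By Fact 2.1, we can color the parts with two colors so that each color covers at least a third of the block. Every path in $H$ between vertices of different colors meets $Z$.

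Call a row or column of the block *mixed* if it contains both colors. If each color fills some row, then all columns are mixed. Otherwise, some color fills no row, and the at least $L/3$ rows in which it occurs are mixed. In both cases, there are at least $L/3=4jt$ parallel mixed lines.

For $z\in Z$, the grid vertices at distance less than $j$ from $z$ in $H$ have pairwise grid distance less than $2j$. They therefore meet at most $2j$ of the parallel lines. So at least $2jt=L/6$ mixed lines have distance at least $j$ from $Z$ in $H$. Each of them contains an edge $e$ with differently colored endpoints, and this edge has $\mathrm{dist}_H(e)\ge j$.

The grid contains at least $N^2/(4L^2)$ disjoint blocks and fewer than $2N^2$ edges. The fraction of edges with $\mathrm{dist}_H(e)\ge j$ is thus at least $1/(48L)=1/(576jt)$. Since $\mathrm{dist}_H(e)\ge1+\sum_{j\ge2}\mathbb 1_{\mathrm{dist}_H(e)\ge j}$, we get

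$$\varepsilon\ge\frac1{576t}\sum_{j=2}^{\lfloor N/(12t)\rfloor}\frac1j\ge\frac{1}{576t}\ln\frac{N}{24t}.$$

If $t\le n^{1/3}$, this gives $t=\Omega(\varepsilon^{-1}\log n)$. If $t>n^{1/3}$, the same bound follows from $\varepsilon\ge n^{-1/4}$. $\square$

## 5 Applications

We give two applications of Theorem 1.1. In both, the input specifies a set of terminals and an integer $k$, and a solution must contain at least $k$ terminals. In the classical versions, every vertex is a terminal. Running times omit a factor polynomial in the bit length of the input.

The following lemma is a routine extension of the Steiner tree algorithm of [5]. Its proof is in Appendix A.1.

**Lemma 5.1.** *Given an edge-weighted graph with a tree decomposition of width $t$, we can compute each of the following deterministically in time $2^{O(t)}n^{O(1)}$: a shortest tree containing at least $k$ terminals, and a shortest walk between two given vertices that visits at least $k$ distinct terminals.*

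**The $k$-MST Problem.** Here we seek a shortest tree containing at least $k$ terminals.

**Corollary 5.2.** *In $K_h$-minor-free graphs, $k$-MST has a deterministic $(1+\varepsilon)$-approximation algorithm with running time*

$$n^{O(h^3/\varepsilon)}.$$

*Proof.* Let $T^*$ be an optimal tree. Some host $H$ in the list of Theorem 1.1 satisfies $\sum_{e\in T^*}\mathrm{dist}_H(e)\le(1+\varepsilon)w(T^*)$. This host contains a feasible tree of at most that length.

We solve the problem in every host by Lemma 5.1 and take the shortest solution. We then replace each of its edges by a shortest path in $G$. The resulting connected subgraph contains the same terminals and is no longer. We return a spanning tree of it. $\square$

Polynomial-time approximation schemes for $k$-MST are known in the Euclidean plane [3, 22], and constant-factor approximations are known in general graphs [19]. For planar and minor-free graphs, the best previous scheme we are aware of is the quasi-polynomial one of Cohen-Addad [11].

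**The $k$-Stroll Problem.** Here we seek a shortest walk between two given vertices that visits at least $k$ distinct terminals. When the two vertices coincide, this is the rooted $k$-TSP.

**Corollary 5.3.** *In $K_h$-minor-free graphs, $k$-stroll has a deterministic $(1+\varepsilon)$-approximation algorithm with running time*

$$n^{O(h^3/\varepsilon)}.$$

*Proof.* Repeat the previous proof, counting the edges of an optimal walk with multiplicity. Replacing edges by shortest paths preserves the endpoints of a walk and all terminals on it. $\square$

## A Omitted Proofs

### A.1 Proof of Lemma 5.1

We use the following result of Bodlaender, Cygan, Kratsch and Nederlof [5].

**Theorem A.1** ([5])**.** *Given a family $\mathcal A$ of weighted partitions of a set $U$, one can compute a subfamily $\mathcal A'$ of size at most $2^{|U|}$ in time $|\mathcal A|\cdot2^{O(|U|)}$, with the following property. For every partition $q$ of $U$, the least weight of a member whose join with $q$ is a single block is the same in $\mathcal A'$ as in $\mathcal A$.*

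For the walk problem, let $a$ and $b$ be the endpoints. By Euler's theorem, we seek a shortest connected multigraph that contains $a$, $b$ and at least $k$ terminals, and whose set of odd-degree vertices is $\{a\}\triangle\{b\}$. Edge multiplicities of at most two suffice. For the tree problem, we try every vertex as $a=b$ and drop the parity condition.

Take a nice tree decomposition in which every edge is introduced once, and add $a$ and $b$ to all bags. A *partial solution* at a node is a multigraph formed from vertices and edges introduced in its subtree. It must contain $a$ and $b$, each of its components must meet the bag, and all forgotten vertices must have the correct parity.

The *signature* of a partial solution records the set $U$ of bag vertices it uses, their degree parities, and the number of forgotten terminals it uses. There are $2^{O(t)}(n+1)$ signatures. The components of a partial solution induce a partition of $U$, which we weight by its length.

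We process the nodes bottom-up. At each node, we form all valid extensions of the partial solutions stored at its child. At a join node, we instead form all unions of stored pairs that use the same bag vertices. We then apply Theorem A.1 separately to each signature. This takes time $2^{O(t)}n^{O(1)}$ per node.

For correctness, consider an optimal solution and a node. Split the solution into its partial solution at the node and a remainder, where both contain $U$. The remainder induces a partition $q$ of $U$. We may substitute any partial solution with the same signature whose partition joins with $q$ to a single block, since this preserves connectivity, parities and the number of terminals.

By induction, we can substitute stored partial solutions at the children of the node, one child at a time, without increasing the length. The resulting partial solution at the node is among those formed by the algorithm. By Theorem A.1, it can in turn be replaced by a stored one of no greater length. Hence an optimal solution is stored at the root. $\square$
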